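\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\hX{\widehat{X}}
\def\cd{\operatorname{cd}}
\def\Pic{\operatorname{Pic}}

\title{Sommese's extension conjecture:\\ The method of concave cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $Y$ be a submanifold of codimension $r$ in a projective manifold $X$ which is cut out by a regular section of an ample vector bundle. In 1976 Sommese conjectured that every surjective morphism $Y\to Z$ with $\dim Y-\dim Z>r$ extends to $X$. This was known for $r=1$ and for special kinds of fibers. Here it is proved in general, and for all smooth subvarieties which are ample in the sense of Ottem. The main step concerns a compact cycle whose degree of concavity exceeds its codimension: every vector bundle on its formal neighborhood has a globally generated twist. It follows that $H^1(S^mN^*)=0$ for all $m\ge 1$ whenever $N$ is an ample vector bundle whose rank is less than the dimension of the base. This bound on the rank is sharp.
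\end{abstract}

\section{Introduction}
Throughout, $X$ is a connected complex projective manifold of dimension $n$ with a very ample line bundle $\cO(1)$, and $Y\subset X$ is a connected closed submanifold of codimension $r\ge 1$. Its ideal sheaf is $I$, its normal bundle is $N$, and $Y_j$ is the subscheme defined by $I^j$, $j\ge 1$. The formal completion of $X$ along $Y$ is denoted by $\hX$. A vector bundle $\cE$ on $\hX$ is a compatible system of vector bundles $\cE_j$ on the $Y_j$. Sheaves are taken in the Zariski topology, and $\PP(N)$ is the bundle of one-dimensional quotients of $N$. Our concern is whether a fibration of $Y$ is the restriction of a fibration of $X$. After some background we state the answer (Theorem \ref{sommese}).

\subsection{Concavity and extension}
\subsubsection{Generalities}
By the theorems of Andreotti and Grauert (\cite{A}, \cite{AG}), pseudoconcavity of a complex manifold forces the cohomology of vector bundles to be finite-dimensional in low degrees. Neighborhoods of compact cycles are a basic source of such manifolds. Hayama, Huckleberry and Latif (\cite{HHL}) proved that a flag domain which does not fiber over a bounded symmetric domain is pseudoconcave. In their method of supporting cycles, the degree of concavity is estimated by the codimension of certain \emph{boundary varieties} inside a single cycle.

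Our hypotheses can be phrased in these terms. Boundary varieties make sense even for cycles which do not move, and their least codimension $c(N)$ still controls the range of finiteness (\S\ref{background}). If $N$ is ample, then $c(N)=\dim Y$. The new observation is that once $c(N)>r$, finite-dimensionality of cohomology forces the \emph{existence} of sections (Theorem \ref{generation}). We apply this with the fibers of a morphism as the cycles.

\subsubsection{Fibrations of ample subvarieties}
Ottem (\cite{O}) defined ampleness for subschemes of any codimension. By \cite[Theorem 5.4]{O}, the submanifold $Y$ is \emph{ample} if and only if $N$ is ample and the coherent cohomological dimension $\cd(X\setminus Y)$ equals $r-1$. The zero scheme of a regular section of an ample vector bundle is ample (\cite[Proposition 4.5]{O}).

Sommese (\cite{S1}) proved that a morphism of relative dimension at least two extends from a smooth ample divisor to the ambient manifold. He conjectured the following statement for zero schemes of regular sections of ample bundles. De Fernex and Lau (\cite{dFL1}, \cite{dFL2}) posed it for ample subvarieties.

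\begin{theorem}\label{sommese}
Let $Y$ be ample in $X$ and let $\pi:Y\to Z$ be a surjective morphism onto a projective variety with $\dim Y-\dim Z>r$. Then $\pi$ extends uniquely to a morphism $X\to Z$.
\end{theorem}

\noindent
Nothing is assumed about the fibers or about the singularities of $\pi$ and $Z$. The obstructions to extension are removed by the following vanishing theorem.

\begin{theorem}\label{vanishing}
Let $N$ be a semiample vector bundle of rank $r\ge1$ on a connected projective manifold $Y$, and suppose that $c(N)>r$. Then
$$H^1(Y,S^mN^*)=0\quad\text{for all } m\ge 1 .$$
In particular this holds if $N$ is ample and $\dim Y>r$.
\end{theorem}

\noindent
As a sample application we extend to all codimensions one of Sommese's obstructions to being an ample divisor.

\begin{corollary}\label{products}
A product of two manifolds, each of dimension greater than $r$, is never an ample subvariety of codimension $r$ in a projective manifold.
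\end{corollary}

\section{Background on cycles and boundary varieties}\label{background}
Let $N$ be a vector bundle on $Y$ and $\varpi:\PP(N)\to Y$ the projection. One calls $N$ \emph{semiample} if a positive power of $\cO_{\PP(N)}(1)$ is globally generated. Let $\Phi$ be the morphism to projective space defined by such a power. No curve is contracted by both $\varpi$ and $\Phi$, so $\varpi$ is finite on the fibers of $\Phi$.

\begin{definition}
The sets $S_L:=\varpi(\Phi^{-1}(L))$, for $L$ in the image of $\Phi$, are the \emph{boundary varieties} of $N$. The \emph{degree of concavity} of $N$ is
$$c(N):=\dim Y-\max_L\dim S_L .$$
\end{definition}

\noindent
This number does not depend on the chosen power. In the language of \cite{S2}, $\dim Y-c(N)$ is the least $k$ for which $N$ is $k$-ample. The restriction of $N$ to an irreducible curve is ample unless that curve lies in some $S_L$. For a connected submanifold $F\subset Y$ we have
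\begin{equation}\label{restriction}
c(N|_F)\ge c(N)-\operatorname{codim}_YF .
\end{equation}

\begin{example}
Suppose that $Y$ moves in a family of cycles whose tangent space $V$ at $[Y]$ generates $N$. Let $V_y$ be the kernel of $V\to N_y$. Then $\Phi$ may be taken to map to the space of nonzero linear forms $L$ on $V$ modulo scalars, and
$$S_L=\{y\in Y: V_y\subset\ker L\}.$$
For the base cycle of a flag domain these are the boundary varieties of \cite{HHL}. There $\ker L$ is the complex tangent space to the boundary of a domain in the cycle space. For the connection with the normal bundle see also \cite{HHS}.
\end{example}

\noindent
We need the formal counterpart of the Andreotti--Grauert theorem. For ample $N$ it is due to Hartshorne (\cite{H1}), and the vanishing used in the general case is Sommese's (\cite{S2}).

\begin{proposition}\label{finiteness}
Let the normal bundle $N$ be semiample and let $p<c(N)$. For every vector bundle $\cF$ on $Y$ we have $H^p(Y,S^jN^*\otimes\cF)=0$ for $j\gg0$. For every vector bundle $\cE$ on $\hX$ the space $H^p(\hX,\cE)$ is finite-dimensional.
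\end{proposition}

\begin{proof}
The higher direct images under $\Phi$ of coherent sheaves vanish in degrees above $\dim Y-c(N)$. The Leray spectral sequence and Serre vanishing therefore give $H^i(Y,S^jN\otimes\cF^*\otimes K_Y)=0$ for $i>\dim Y-c(N)$ and $j\gg 0$. Serre duality yields the first claim.

The spaces $H^i(Y_j,\cE_j)$ are finite-dimensional and so satisfy the Mittag-Leffler condition. Hence $H^p(\hX,\cE)=\varprojlim H^p(Y_j,\cE_j)$. The kernel of $\cE_{j+1}\to\cE_j$ is $S^jN^*\otimes\cE_1$, so the maps in this inverse system are injective for $j\gg0$.
\end{proof}

\section{Related results}
For $r=1$, Theorem \ref{sommese} rests on Kodaira vanishing (\cite{S1}). In higher codimension the closest results known to us are those of de Fernex and Lau. They proved the conjecture for smooth or mildly singular fibrations with rationally connected fibers (\cite{dFL2}), using deformations of rational curves and building on \cite{BdFL}. Further special cases are obtained in \cite{dFL1} from a Grothendieck--Lefschetz theorem for ample subvarieties.

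For ample $N$ and $m=1$, Theorem \ref{vanishing} is contained in Le Potier's theorem (\cite{LP}). The standard extensions of that theorem to tensor products (see \cite[\S7.3]{La}) apply to $H^1(S^mN^*)$ under a bound on $\dim Y$ which grows with $m$, whereas the extension problem involves all $m$. Symmetric powers were studied by Faltings (\cite{F3}) in connection with submanifolds of projective space. The full analogue of Le Potier's theorem is false for them (\cite{PLS}, \cite{De}).

Algebraization of formal vector bundles goes back to Grothendieck's work on ample divisors and complete intersections (\cite{G}, see also \cite{H2}). Faltings treated subvarieties of small codimension in projective and homogeneous spaces (\cite{F1}, \cite{F2}). Theorem \ref{generation} below requires no homogeneity, no global equations and no deformations of $Y$. Its proof passes between complete and torsion sheaves in the spirit of Greenlees--May duality (see \cite{AJL}), but uses no result of that theory.

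\section{Vector bundles near a concave cycle}
In this section $N$ is semiample with $c(N)>r$, and $\cE$ is a vector bundle on $\hX$.

\subsection{Basic construction}
We first turn $\cE$ into a complex of quasi-coherent sheaves on $X$. Fix a finite affine open cover of $X$, and let $i_U:U\to X$ be the inclusion of an intersection of its members. The module $E_U:=\varprojlim\Gamma(U,\cE_j)$ is finitely generated and projective over the $I$-adic completion of $\cO(U)$. In particular it is flat over $\cO(U)$. Put
$$\cC^p:=\bigoplus_U (i_U)_*\widetilde{E_U},$$
where $U$ runs through the $(p+1)$-fold intersections. With the \v Cech differential $d$ this is a bounded complex $\cC$ of flat quasi-coherent sheaves in degrees $p\ge0$. Since the maps $i_U$ are affine, it has the following properties.
\begin{enumerate}
\item[(a)] For every coherent sheaf $\cF$, the sheaves $\cF\otimes\cC^p$ have no higher cohomology.
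\item[(b)] If $I^j\cF=0$, then $\cF\otimes\cC$ is the \v Cech resolution of $\cF\otimes\cE_j$.
\item[(c)] The complex $\Gamma(X,\cC(t))$ computes $H^\bullet(\hX,\cE(t))$.
\end{enumerate}
By studying this complex we will prove the main result of the section.

\begin{theorem}\label{generation}
Suppose that $N$ is semiample and $c(N)>r$. For every vector bundle $\cE$ on $\hX$ and all $t\gg0$, the bundle $\cE(t)$ is generated by finitely many global sections.
\end{theorem}

\noindent
The proof occupies the next two paragraphs. The kernel of a surjection of vector bundles on $\hX$ is again a vector bundle, so two applications of the theorem give a presentation
\begin{equation}\label{presentation}
\cO_{\hX}(-t_1)^{\oplus b_1}\longrightarrow\cO_{\hX}(-t_0)^{\oplus b_0}\longrightarrow\cE\longrightarrow0 .
\end{equation}
We deduce the vanishing theorem first. Passing from $H^1$ to a Picard group by the exponential is a familiar device in the case of line bundles (compare \cite{M}, \cite{R}).

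\bigskip\noindent
\textit{Proof of Theorem \ref{vanishing}.}
Let $\tau:T\to Y$ be the total space of $N$, and let $X$ be its completion to a $\PP^r$-bundle. Identify $Y$ with the zero section, whose normal bundle is $N$. The weight decomposition for the action of $\CC^*$ on $T$ gives
$$\cO_{\hX}=\cO_Y\oplus\widehat I,\qquad \widehat I=\prod_{j\ge1}S^jN^*,\qquad \cO_{\hX}^*=\cO_Y^*\times(1+\widehat I).$$
The map $\exp:\widehat I\to1+\widehat I$ is an isomorphism. Thus $S^mN^*$ is a direct summand of the sheaf of abelian groups $\cO_{\hX}^*$, and $H^1(Y,S^mN^*)$ injects into the kernel of $\Pic\hX\to\Pic Y$. It remains to show that a line bundle $\cL$ on $\hX$ which is trivial on $Y$ is trivial.

Since $\tau^*:\Pic Y\to\Pic T$ is bijective, $\cO(1)|_T\cong\tau^*\cO_Y(1)$. By Proposition \ref{finiteness}, for every $t$,
$$H^0(\hX,\cO(t))=\prod_{j\ge0}H^0(Y,S^jN^*(t))=\bigoplus_{j\ge0}H^0(Y,S^jN^*(t))=H^0(T,\cO(t)).$$
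So the matrix in a presentation (\ref{presentation}) of $\cL$ is defined on $T$. Its cokernel is a coherent sheaf $\cF$ on $T$ with completion $\cL$, and $\cF$ is therefore invertible near $Y$. The reflexive hull $\cF^{**}$ has rank one on the smooth variety $T$, so it is a line bundle. It is trivial on $Y$ and hence on $T$. Its completion is $\cL$, which is therefore trivial.\qed

\subsection{Resolutions with fixed twists}
Write $\cE_j^*$ for the dual of $\cE_j$ as a bundle on $Y_j$, and define
$$\cG_j:=\mathcal{E}xt^r_{\cO_X}(\cE_j^*,\cO_X).$$
For a vector bundle $\cF$ on $Y$, the sheaf $\mathcal{E}xt^i_{\cO_X}(\cF,\cO_X)$ is $\cF^*\otimes\det N$ for $i=r$ and is zero otherwise. The sheaf $\cE_j^*$ has a filtration with quotients $S^iN^*\otimes\cE_1^*$, $0\le i<j$. Consequently
\begin{equation}\label{dual}
R\mathcal{H}om(\cE_j^*,\cO_X)=\cG_j[-r],
\end{equation}
and $\cG_j$ has a filtration with quotients $S^iN\otimes\cE_1\otimes\det N$, $0\le i<j$. In particular, the stalks of $\cG_j$ have projective dimension at most $r$.

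\begin{lemma}\label{uniform}
There are integers $a_0,\dots,a_r$, independent of $j$, such that every $\cG_j$ fits into an exact sequence
$$K_j^0\to K_j^1\to\dots\to K_j^r\to\cG_j\to0$$
in which $K_j^p$ is a finite direct sum of copies of $\cO(-a_p)$.
\end{lemma}

\begin{proof}
The bundle $\cO_{\PP(N)}(1)$ is nef and $\cO_{\PP(N)}(1)\otimes\varpi^*\cO(1)$ is ample. Fujita's theorem (\cite[Theorem 1.4.35]{La}) says that Serre vanishing for a fixed coherent sheaf holds uniformly under all additional nef twists. It gives an integer $s$ such that $S^iN\otimes\cE_1\otimes\det N\otimes\cO(t)$ has no higher cohomology for $i,t\ge s$. Serre vanishing takes care of the finitely many $i<s$. By the filtration above, there is an integer $t_0$, independent of $j$, such that $\cG_j(t)$ has no higher cohomology for $t\ge t_0$.

Fix $b\ge0$ such that $\cO_X(t)$ has no higher cohomology for $t\ge b$. Let $\cG$ be any coherent sheaf whose twists by $t\ge t_0$ have no higher cohomology, and put $a=t_0+n$. Then $\cG$ is $a$-regular. By Mumford's theorem (\cite[\S1.8]{La}), the map
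$$H^0(\cG(a))\otimes\cO(-a)\to\cG$$
is surjective, and it is surjective on global sections after twisting by any $t\ge a$. The long exact sequence shows that the twists of its kernel by $t\ge a+b$ have no higher cohomology. We may therefore repeat the construction with the kernel. This proves the lemma with $a_r=t_0+n$ and $a_{p-1}=a_p+b+n$.
\end{proof}

\noindent
Regard $K_j=(K_j^0\to\dots\to K_j^r)$ as a complex in degrees $0,\dots,r$. Let $\overline K_j$ be obtained from it by replacing $K_j^0$ with its image in $K_j^1$. This image is an $r$-th syzygy of $\cG_j$, so it is locally free. There are two consequences.
\begin{enumerate}
\item[(d)] At every point of $X$, the natural chain map $K_j\to\overline K_j$ has a right inverse on stalks.
\item[(e)] The dual complex $\overline K_j^{\vee}$, in degrees $-r,\dots,0$, is a locally free resolution of $\cE_j^*$.
\end{enumerate}
For (d), split the surjection in degree zero. For (e), note that $\overline K_j$ represents $\cG_j[-r]$ and apply biduality to (\ref{dual}).

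\subsection{A coherent subcomplex}
The inequality $c(N)>r$ is used in the following lemma.

\begin{lemma}\label{coherent}
There is a subcomplex $\cP\subset\cC$ of coherent sheaves such that, for every $j$, every chain map $K_j\to\cC$ is homotopic to one with image in $\cP$.
\end{lemma}

\begin{proof}
Put $\cP^p=0$ for $p>r$ and proceed by descending induction. Given $\cP^{p+1}$ with $0\le p\le r$, consider
$$W^p:=\{u\in\Gamma(\cC^p(a_p)): du\in\Gamma(\cP^{p+1}(a_p))\}\,\big/\,d\,\Gamma(\cC^{p-1}(a_p)).$$
The map $d$ sends $W^p$ to the finite-dimensional space $\Gamma(\cP^{p+1}(a_p))$. By (c) its kernel is $H^p(\hX,\cE(a_p))$. Since $p\le r<c(N)$, Proposition \ref{finiteness} shows that $W^p$ is finite-dimensional. Choose representatives of a basis, regard them as maps $\cO(-a_p)\to\cC^p$, and let $\cP^p$ be the sum of their images. This sheaf is coherent and $d\cP^p\subset\cP^{p+1}$.

Now let $\varphi:K_j\to\cC$ be a chain map which has image in $\cP$ in all degrees above $p$. For $p=r$ this is no condition. On each summand $\cO(-a_p)$ of $K^p_j$, the map $\varphi^p$ defines an element of $W^p$. Hence there is a map $h:K_j^p\to\cC^{p-1}$ such that $\varphi^p-dh$ has image in $\cP^p$. Replacing $\varphi$ by $\varphi-dh-hd$ changes it only in degrees $p$ and $p-1$. We continue in this way down to $p=0$.
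\end{proof}

\noindent
\textit{Proof of Theorem \ref{generation}.}
By (e) and the flatness of $\cC$, the map
$$\mathcal{H}om^\bullet(\overline K_j,\cC)=\overline K_j^{\vee}\otimes\cC\longrightarrow\cE_j^*\otimes\cC$$
is a quasi-isomorphism. By (a) it remains one on global sections, and by (b) the right-hand side resolves $\cE_j^*\otimes\cE_j$. The identity of $\cE_j$ is therefore represented by a chain map $\varphi_j:\overline K_j\to\cC$.

Fix $y\in Y$ and put $A=\cO_{X,y}$. In this paragraph and the next, all sheaves stand for their stalks at $y$. Lemma \ref{coherent}, applied to the composite $K_j\to\overline K_j\to\cC$, together with (d), shows that $\varphi_j$ is homotopic at $y$ to a map into $\cP$. Choose a quasi-isomorphism $Q\to\cP$ from a bounded above complex of finite free $A$-modules. The essential point is that $Q$ does not depend on $j$. Since $H^0(\overline K_j^\vee\otimes Q)=H^0(\overline K_j^\vee\otimes\cP)$, the class of $\varphi_j$ lies in the image of the upper arrow of the commutative diagram
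$$
\begin{array}{ccl}
H^0(\overline K_j^\vee\otimes Q)&\longrightarrow&H^0(\overline K_j^\vee\otimes\cC)\\
\downarrow&&\qquad\downarrow\\
H^0(\cE_j^*\otimes Q)&\longrightarrow&H^0(\cE_j^*\otimes\cC)=\cE_j^*\otimes\cE_j .
\end{array}
$$
Thus the identity of $\cE_j$ lies in the image of the lower arrow. As $\cE_j^*$ is free over $A/I^j$, it follows that
\begin{equation}\label{onto}
H^0(Q/I^jQ)\longrightarrow H^0(\cC/I^j\cC)=\cE_j\quad\text{is surjective for every } j .
\end{equation}

By the Artin--Rees lemma we can choose $j$ with $dQ^0\cap I^jQ^1\subset I\,dQ^0$. Given $v\in\cE_1$, lift it to $\cE_j$. By (\ref{onto}) there is an element $x\in Q^0$ with $dx\in I^jQ^1$ which maps to $v$. Write $dx=dx'$ with $x'\in IQ^0$. Then $x-x'$ is a cocycle of $Q$ which also maps to $v$. Its image in $\cC^0$ is a cocycle of $\cC$ lifting $v$.

Since $y$ was arbitrary, the quasi-coherent sheaf $\cH:=\ker(\cC^0\to\cC^1)$ maps onto $\cE_1$. So does some coherent subsheaf $\cH'\subset\cH$. For $t\gg0$ the sheaf $\cH'(t)$ is generated by finitely many sections. These lie in $\Gamma(\cH(t))=H^0(\hX,\cE(t))$ and generate $\cE_1(t)$. By Nakayama's lemma they generate $\cE(t)$.\qed

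\section{Extension of fibrations}
Let $\pi:Y\to Z$ be a surjective morphism onto a projective variety of dimension $e$. We assume that $N$ is semiample with
\begin{equation}\label{bound}
c(N)>r+e .
\end{equation}
For ample $N$ this is the inequality in Theorem \ref{sommese}.

\subsection{Relative vanishing}
Theorem \ref{vanishing} applies to the smooth fibers of $\pi$. The remaining fibers are handled by a variant of Ramanujam's argument with the Hodge index theorem (\cite{R}).

\begin{proposition}\label{relative}
For every vector bundle $B$ on $Z$ and every $m\ge1$, the bundle $\cV=S^mN^*\otimes\pi^*B$ satisfies $H^0(Y,\cV)=H^1(Y,\cV)=0$.
\end{proposition}

\begin{proof}
We begin with an observation. Let $W\subset Y$ be an irreducible subvariety with $\dim W>\dim Y-c(N)$. Then $N$ is ample on a general complete intersection curve $C\subset W$ of sufficiently high degree. Indeed, the boundary varieties form a bounded family, so each is cut out set-theoretically by forms of a fixed degree $d_0$. None of them contains $W$. A general $C$ of high degree passes through so many general points of $W$ that every form of degree $d_0$ vanishing on $C$ vanishes on $W$. Hence $C$ lies in no boundary variety.

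Let $Z^\circ\subset Z$ be a dense smooth open set over which $\pi$ is smooth, and let $F$ be a connected component of a fiber over $Z^\circ$. By the observation, $H^0(F,\cV|_F)=0$, and so $H^0(Y,\cV)=0$. By (\ref{restriction}) and (\ref{bound}) we have $c(N|_F)>r$, and Theorem \ref{vanishing} gives $H^1(F,\cV|_F)=0$. Thus $\pi_*\cV$ and $R^1\pi_*\cV$ vanish on $Z^\circ$. This finishes the proof if $e=0$.

Suppose that $e\ge1$. Choose a very ample divisor $H$ on $Z$ which contains $Z\setminus Z^\circ$. Since $Z\setminus H$ is affine,
$$\varinjlim_k H^1(Y,\cV(k\pi^*H))=H^1(Y\setminus\pi^{-1}(H),\cV)=0 .$$
Every class in $H^1(Y,\cV)$ therefore comes from a section $s$ of $\cV(D)|_D$, where $D=k\pi^*H$ for some $k\ge1$. We claim that $s=0$.

Otherwise let $D_1\le D$ be the largest effective divisor on which $s$ vanishes, and put $D_2=D-D_1\ne0$. Then $s$ is a section of $\cV(D_2)|_{D_2}$ whose restriction to each reduced irreducible component of $D_2$ is nonzero. Let $f=\dim\pi(D_2)$, so that $f\le e-1$. Intersect $Y$ with the preimages of $f$ general members of $|H|$. By Bertini's theorems the result is a connected manifold $Y'$, and $\pi$ is nonconstant on it. The divisor $D_2|_{Y'}$ is nonzero. Each of its components $W$ is mapped to a point, satisfies $s|_W\ne0$, and has dimension
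$$\dim Y-f-1\ge\dim Y-e>\dim Y-c(N).$$

Now let $\Sigma\subset Y'$ be a general complete intersection surface of high degree. On each curve $C=W\cap\Sigma$, the bundle $N$ is ample and $\pi^*B$ is trivial. So $s$ gives a generically nonzero map $S^mN|_C\to\cO(D_2)|_C$, which forces $D_2\cdot C>0$. Summing over the components, we obtain $(D_2|_\Sigma)^2>0$. On the other hand, $\pi^*H|_\Sigma$ is nef, numerically nonzero and orthogonal to $D_2|_\Sigma$. This contradicts the Hodge index theorem.
\end{proof}

\subsection{Extension to the formal neighborhood}

\begin{theorem}\label{formal}
If $N$ is semiample and $c(N)>r+\dim Z$, then $\pi$ extends uniquely to a morphism $\widehat\pi:\hX\to Z$.
\end{theorem}

\begin{proof}
Embed $Z$ in $\PP^M$ and suppose that $\pi$ has been extended to $\pi_j:Y_j\to Z$. The ideal of $Y_j$ in $Y_{j+1}$ is $S^jN^*$. The obstruction to extending $\pi_j$ to a morphism $\pi_{j+1}:Y_{j+1}\to\PP^M$ lies in $H^1(Y,S^jN^*\otimes\pi^*T_{\PP^M})$, and two extensions differ by a section of the same bundle. By Proposition \ref{relative} there is exactly one extension. If $g$ is a form of degree $k$ vanishing on $Z$, then $\pi_{j+1}^*g$ vanishes on $Y_j$. It therefore lies in $H^0(Y,S^jN^*\otimes\pi^*\cO_Z(k))=0$. Thus $\pi_{j+1}$ factors through $Z$.
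\end{proof}

\subsection{Extension to the ambient manifold}
Assume now that $Y$ is ample and of positive dimension. The equality $\cd(X\setminus Y)=r-1$ has two consequences. First, $Y$ meets every closed subvariety of dimension at least $r$, because a projective variety has cohomological dimension equal to its dimension. Second, $\cd(X\setminus Y)<n-1$, so by \cite[Theorem III.3.4]{H2} restriction is an isomorphism
\begin{equation}\label{lef}
H^0(X,\cO(t))\cong H^0(\hX,\cO(t))\quad\text{for all } t .
\end{equation}

\bigskip\noindent
\textit{Proof of Theorem \ref{sommese}.}
We may assume that $e\ge1$. Choose coordinates $z_0,\dots,z_M$ on $\PP^M\supset Z$ such that $(z_0:\dots:z_e)$ defines a finite morphism $q:Z\to\PP^e$. Let $\widehat\pi$ be the extension given by Theorem \ref{formal}. The line bundle $\cL=\widehat\pi^*\cO_Z(1)$ is generated by the sections $s_i=\widehat\pi^*z_i$. By Theorem \ref{generation}, some twist $\cL^{-1}(t)$ is generated by sections $u_1,\dots,u_l$.

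By (\ref{lef}) the products $s_iu_\nu$ extend to sections $\sigma_{i\nu}$ of $\cO(t)$ on $X$, and every homogeneous relation among them which holds on $\hX$ holds on $X$. So the matrix $(\sigma_{i\nu})$ has generic rank one, and its nonzero columns define a single rational map $\rho:X\dashrightarrow Z$. At each point of $Y$ some column does not vanish. Hence $\rho$ is regular near $Y$, and it restricts to $\pi$.

Write $q\circ\rho$ in terms of $e+1$ sections of a line bundle which have no common divisorial zero. Since $X$ is smooth, their common zero set is the indeterminacy locus of $q\circ\rho$, which is disjoint from $Y$. But any component of this set has dimension at least
$$n-e-1=(\dim Y-e)+r-1\ge2r$$
and would meet $Y$. So $q\circ\rho$ is a morphism. The closure of the graph of $\rho$ lies in $X\times_{\PP^e}Z$ and is thus finite and birational over $X$. As $X$ is normal, $\rho$ is a morphism.

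Finally, two extensions of $\pi$ agree on $\hX$ by Theorem \ref{formal}, and hence on $X$.\qed

\bigskip\noindent
\textit{Proof of Corollary \ref{products}.}
If $Y$ were such a product, both projections would extend to $X$ and define a retraction $\rho:X\to Y$. By Ottem's Lefschetz theorem (\cite[\S5]{O}), the map $H^2(X,\mathbb{Q})\to H^2(Y,\mathbb{Q})$ is injective for ample $Y$ of dimension at least two. An ample class $h$ on $X$ would then equal $\rho^*(h|_Y)$. This gives $h^n=0$, which is absurd.\qed

\bigskip\noindent
We also obtain Grothendieck's effective Lefschetz property.

\begin{corollary}
If $Y$ is ample and $\dim Y>r$, then every vector bundle on $\hX$ is the completion of a vector bundle on a Zariski open neighborhood of $Y$.
\end{corollary}

\begin{proof}
By (\ref{lef}) the matrix in (\ref{presentation}) is defined on $X$. Its cokernel has completion $\cE$ and is therefore locally free near $Y$.
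\end{proof}

\section{Explicit examples}
We close by showing that the inequalities in Theorems \ref{vanishing}, \ref{generation} and \ref{formal} cannot be weakened, and by computing $c(N)$ in two Grassmannians.

\subsection{Projective spaces}
Let $Y=\PP^r$ and $N=T_{\PP^r}$. Then $N$ is ample, $c(N)=r$ and $H^1(Y,N^*)\ne0$. So Theorem \ref{vanishing} fails when $c(N)=r$. Its deduction from Theorem \ref{generation} used no inequality other than $c(N)>0$, so that theorem also fails when $c(N)=r$.

For Theorem \ref{formal}, take the Segre variety $Y=\PP^1\times\PP^r\subset\PP^{2r+1}$ and its projection $\pi$ to $\PP^1$. Here $N$ is ample and $c(N)=r+\dim Z$. If $\pi$ extended to $Y_2$, the Chern class of $\pi^*\cO(1)$ in $H^1(Y,\Omega^1_Y)$ would come from $H^1(Y,\Omega^1_{\PP^{2r+1}}|_Y)$. By the Euler sequence the latter space is spanned by the hyperplane class. So $\pi$ does not extend even to first order.

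\subsection{Grassmannians}
Let $Y$ be the Grassmannian of Lagrangian subspaces of $\CC^{2r}$, with tautological subbundle $\mathcal{U}$, and let $N=\mathcal{U}^*$. A boundary variety consists of the subspaces which contain a given line, so $c(N)=r$. Since $S^2N^*=\Omega^1_Y$, we have $H^1(Y,S^2N^*)\ne0$, although $\dim Y=r(r+1)/2$ can be much larger than $r$. For semiample bundles, therefore, the degree of concavity cannot be replaced by the dimension.

Finally, consider the $SU(p,p')$-flag domain of positive $k$-planes in $\CC^{p+p'}$, where $0<k<p$ and $p'\ge1$. Its base cycle is $Y=Gr_k(\CC^p)$, with $N=(\mathcal{U}^*)^{\oplus p'}$ and $r=kp'$. The boundary variety of $L=(v_1,\dots,v_{p'})\in(\CC^p)^{p'}$ is the set of planes containing all the $v_i$. It is largest when the $v_i$ span a line, and so $c(N)=p-k$. Thus Theorem \ref{generation} applies to the base cycle as soon as $p>k(p'+1)$.

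\end{document}
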